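# A Subquadratic Approximation Scheme for Betweenness Centrality, and Its Limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brandes' algorithm computes betweenness centrality in $O(nm)$ time on an unweighted graph with $n$ vertices and $m$ edges. Sampling algorithms are faster, but their worst-case guarantees are additive or require the vertex to be very central. We give the first truly subquadratic approximation scheme with *relative* error for an arbitrary vertex of an arbitrary unweighted undirected graph. For any $h$ given vertices, it computes all their centralities within a factor $1\pm\varepsilon$ in
$$\tilde O\big(\varepsilon^{-1}\min\{m^{8/5}h^{2/5},\; m\,n^{2/3}h^{1/3}\}\big)$$
time. Under the All-Nodes $k$-Cycle hypothesis, the bound $m^{8/5}h^{2/5}$ is optimal on sparse graphs up to subpolynomial factors, over the whole range from one vertex to all vertices. We also show that, under the moderate-dimension Orthogonal Vectors conjecture, high precision requires essentially quadratic time even for one vertex of a *planar* graph of maximum degree three.

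## 1 Introduction

Betweenness centrality, introduced by Freeman [17], scores a vertex by the share of shortest paths that use it. Let $\sigma_{st}$ count the shortest $s$-$t$-paths, and let $\sigma_{st}(v)$ count those having $v$ as an inner vertex. Then
$$C_B(v):=\sum_{s,t\in V}\delta_v(s,t),\qquad\text{where }\ \delta_v(s,t):=\sigma_{st}(v)/\sigma_{st}.$$
Brandes [9] computes these values in $O(nm)$ time, which is quadratic even on sparse graphs. Bentert, Dittmann, Kellerhals, Nichterlein, and Niedermeier [6] replaced the factor $m$ by the feedback edge number and asked which other structural parameters permit provable speedups. Coudert, Ducoffe, and Popa [13] treated some classes of bounded clique-width. Algebraic methods help on dense graphs [4, 20]. None of these results gives a subquadratic bound on general sparse graphs, even for one vertex.

Much work has therefore gone into sampling [5, 8, 10, 19, 22]. The usual guarantee is an additive error of $\varepsilon n^2$, although a positive centrality can be as small as $\Theta(1/n)$. Bader et al. [5] obtain relative error, but their number of samples grows with $n^2/C_B(v)$. Chehreghani [12] samples sources non-uniformly, but the ideal distribution depends on the quantities to be computed. We study the problem with no assumption on the centralities.

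> **Relative Betweenness Centrality**
>
> **Input:** An unweighted undirected graph $G$, a set $U$ of $h$ vertices, and $\varepsilon\in[1/n,1]$.
>
> **Task:** Compute for each $v\in U$ a number within $\varepsilon\, C_B(v)$ of $C_B(v)$.

The known reductions suggest that this should take quadratic time already for $h=1$. Abboud, Grandoni, and Vassilevska Williams [3] gave a conditional quadratic lower bound for every finite approximation factor when edges have weights. For unweighted graphs, such bounds are known for exact computation [7], also with bounded degree [14] and logarithmic treewidth [13].

Our main result is that the unweighted problem is polynomially easier. We solve it in $\tilde O(m^{8/5}h^{2/5}/\varepsilon)$ time and in $\tilde O(mn^{2/3}h^{1/3}/\varepsilon)$ time (Theorem 1). For constant $\varepsilon$ and $h\le n^{1-\Omega(1)}$, this beats Brandes' bound by a polynomial factor at every density. To the best of our knowledge, no truly subquadratic algorithm for sparse graphs was known even for one vertex and a constant factor.

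Two reductions show how far this can go. First, a polynomial improvement on $m^{8/5}h^{2/5}$ would refute the All-Nodes $k$-Cycle hypothesis of Abboud et al. [2] (Theorem 2). Second, computing one centrality to $b$ bits in $n^{2-\Omega(1)}b^{O(1)}$ time on planar graphs would refute the moderate-dimension Orthogonal Vectors conjecture [18] (Theorem 3). In contrast, the diameter and the sum of all distances of a planar graph can be computed in truly subquadratic time [11]. Conditional lower bounds for static planar problems are rare [1], and we know of none for betweenness.

The earlier lower bounds were stated under SETH, which fails by the recently announced refutation of ETH [21]; see also [15]. We do not assume SETH, and we are not aware of a refutation of either hypothesis above. Theorems 2 and 3 are stated as reductions, and Theorem 1 is unconditional.

**Notation.** Graphs are simple and connected, with $n\ge3$, so $n\le 2m$. We write $d(s,t)$ for the distance and $N(v)$ for the neighborhood, and we set $\sigma_{ss}=1$. The function $\delta_v$ is symmetric and vanishes if $v\in\{s,t\}$. Otherwise,
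$$\delta_v(s,t)=\begin{cases}\sigma_{sv}\sigma_{vt}/\sigma_{st}&\text{if } d(s,t)=d(s,v)+d(v,t),\\ 0&\text{otherwise.}\end{cases}\tag{1}$$
In particular, distinct non-adjacent $x,y\in N(v)$ satisfy
$$\delta_v(x,y)=1/|N(x)\cap N(y)|.\tag{2}$$
The notation $\tilde O$ hides polylogarithmic factors. "With high probability" means with probability at least $1-n^{-c}$ for any prescribed constant $c$.

**Paper outline.** Section 2 presents the algorithm, assuming that certain sets of neighbors are given. Section 3 finds these sets and proves Theorem 1. Sections 4 and 5 contain the two reductions. Two calculations are deferred to the appendix.

## 2 Algorithm Overview

**Existing algorithmic approaches.** Our basic operation is Brandes' breadth-first search with target weights, as in [6, Lemma 4]. We call one application of the next lemma a *search*. Arithmetic has unit cost until Section 3.3.

**Lemma 1** ([6, 9]). *Given $s\in V$ and $g\colon V\to\mathbb R$, each of the following can be computed in $O(m)$ time:*

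* *(a) $\sum_t g(t)\delta_v(s,t)$ for all $v\in V$;*
* *(b) $\delta_v(s,y)$ for all adjacent $v$ and $y$;*
* *(c) $\delta_v(s,t)$ for one given $v$ and all $t\in V$.*

*Proof.* Breadth-first search gives all distances and path counts from $s$, and likewise from $v$. Equation (1) then gives (b) and (c). For $v\ne s$, the sum $D(v)$ in (a) satisfies
$$D(v)=\sum_w\frac{\sigma_{sv}}{\sigma_{sw}}\big(g(w)+D(w)\big),$$
where $w$ ranges over the neighbors of $v$ with $d(s,w)=d(s,v)+1$. We evaluate this in order of decreasing distance from $s$. ∎

Thus a search reveals one row of the matrix $\delta_v$, and we want the sum of all entries. Uniform sampling fails if this sum is concentrated in a small block.

**Outline of the algorithmic approach.** We show that every column of $\delta_v$ is dominated by the columns of the neighbors of $v$. Searches from well-chosen neighbors therefore reveal the rows in which a heavy block can lie. We sample these rows more often, and we use an estimator whose error is the *product* of a row error and a column error.

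### 2.1 Bounding the matrix by its neighbor columns

**Lemma 2.** *Let $t\ne v$, and let $N_t$ be the set of neighbors of $v$ on shortest $v$-$t$-paths. Then $\delta_v(s,t)\le\max_{y\in N_t}\delta_v(s,y)$ for every $s$.*

*Proof.* Assume $\delta_v(s,t)>0$. Every $y\in N_t$ follows $v$ on some shortest $s$-$t$-path. Hence $d(s,y)=d(s,v)+1$ and $\delta_v(s,y)=\sigma_{sv}/\sigma_{sy}$.

All vertices of $N_t$ have the same distance from $s$, so a shortest $s$-$t$-path contains at most one of them. This gives $\sigma_{st}\ge\sum_{y\in N_t}\sigma_{sy}\sigma_{yt}$. Since $\sigma_{vt}=\sum_{y\in N_t}\sigma_{yt}$,
$$\delta_v(s,t)\le\frac{\sum_{y\in N_t}\sigma_{sv}\sigma_{yt}}{\sum_{y\in N_t}\sigma_{sy}\sigma_{yt}}\le\max_{y\in N_t}\frac{\sigma_{sv}}{\sigma_{sy}}.\qquad∎$$

We cannot afford a search from every neighbor. The following subsets suffice.

**Definition 1.** Let $W\ge1$ be an integer. A set $Y_v\subseteq N(v)$ is a *$W$-guard* of $v$ if $\delta_v(x,y)\le C_B(v)/W^2$ for all $x\in N(v)$ and $y\in N(v)\setminus Y_v$. Given a guard, we put
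$$u_v(s):=\sum_{y\in Y_v}\delta_v(s,y),\qquad \Lambda_v:=\sum_s u_v(s).$$

The whole neighborhood is always a guard. The empty set is a guard whenever $C_B(v)\ge W^2$.

**Lemma 3.** *For a $W$-guard, $\Lambda_v\le C_B(v)$, and $\delta_v(s,t)\le u_v(s)+C_B(v)/W^2$ for all $s,t$.*

*Proof.* The number $\Lambda_v$ is a sum of distinct entries of $\delta_v$, which gives the first claim. For the second we may assume $s,t\neq v$. By Lemma 2, $\delta_v(s,t)\le\delta_v(s,y)$ for some $y\in N(v)$. If $y\in Y_v$, this is at most $u_v(s)$. Otherwise, symmetry and Lemma 2 give $x\in N(v)$ with $\delta_v(s,y)\le\delta_v(x,y)\le C_B(v)/W^2$. ∎

### 2.2 Sampling rows and columns

The estimator below uses the product form of the error familiar from doubly robust estimation [23]. Its weights follow the balance heuristic of Veach and Guibas [24].

> **Algorithm 1:** One round of estimation, given a $W$-guard for each $v\in U$.
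>
> 1. Set $a:=\lceil4W/\varepsilon\rceil$ and $q:=\lceil4n/(W\varepsilon)\rceil$. All draws are independent.
> 2. Draw two multisets $S$ and $T$, each of $q$ uniformly random vertices. Let $Z_t$ be $n/q$ times the multiplicity of $t$ in $T$.
> 3. For each $v\in U$:
>    * Draw a multiset $S_v$ of $a$ vertices from the distribution $u_v/\Lambda_v$, and set $\lambda_v(s):=q/n+a\,u_v(s)/\Lambda_v$. If $\Lambda_v=0$, use $S_v:=\emptyset$ and $\lambda_v(s):=q/n$.
>    * Let $X_s$ be the total multiplicity of $s$ in $S$ and $S_v$, divided by $\lambda_v(s)$.
>    * Output $\widehat C(v):=\sum_{s,t}\delta_v(s,t)\,\big(Z_t+X_s(1-Z_t)\big)$.

**Lemma 4.** *For every $v\in U$, $\ \mathbb E\big[(\widehat C(v)-C_B(v))^2\big]\le\varepsilon^2C_B(v)^2/8$.*

*Proof.* Write $B=C_B(v)$. For any $f\colon V\to\mathbb R$, the sum $\sum_sf(s)X_s$ has mean $\sum_sf(s)$. It consists of one independent term $f(s)/\lambda_v(s)$ per draw. Bounding the variance of each term by its second moment gives
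$$\mathbb E\Big[\Big(\sum_sf(s)(1-X_s)\Big)^2\Big]\le\sum_s\frac{f(s)^2}{\lambda_v(s)}.\tag{3}$$
The same holds for $Z$, with $q/n$ in place of $\lambda_v$. Now
$$B-\widehat C(v)=\sum_{s,t}\delta_v(s,t)(1-X_s)(1-Z_t).$$
Condition on $T$ and apply (3) with $f(s)=\sum_t\delta_v(s,t)(1-Z_t)$. Then apply (3) for $Z$ to each $f(s)$. This yields
$$\mathbb E\big[(B-\widehat C(v))^2\big]\le\frac nq\sum_{s,t}\frac{\delta_v(s,t)^2}{\lambda_v(s)}.$$
By Lemma 3,
$$\frac{\delta_v(s,t)}{\lambda_v(s)}\le\frac{\Lambda_v}{a}+\frac{Bn}{W^2q}\le B\Big(\frac1a+\frac n{W^2q}\Big).$$
The mean squared error is therefore at most $B^2\big(\frac n{aq}+\frac{n^2}{W^2q^2}\big)\le\varepsilon^2B^2/8$. ∎

**Proposition 1.** *Given $W$-guards $Y_v$ for all $v\in U$, with union $Y$, Relative Betweenness Centrality can be solved with high probability in time*
$$O\big(m|Y|+m\,(n/W+hW)\,\varepsilon^{-1}\log n\big).$$

*Proof.* By Lemma 4 and Markov's inequality, one round fails for a fixed $v$ with probability at most $1/8$. If $C_B(v)=0$, the output is exactly zero. We return, for each $v$, the median of $O(\log n)$ rounds.

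Before the first round, we search from every $y\in Y$ and store $\sum_s\delta_v(s,y)$ for each $v$ with $y\in Y_v$. These $O(m)$ numbers determine all $\Lambda_v$. A round is implemented as follows.

* For $t\in T$, Lemma 1(a) with $g=1$ gives the contribution of $t$ to $\sum_{s,t}\delta_v(s,t)Z_t$ for all $v$ at once.
* For $s\in S$, Lemma 1(a) with $g=1-Z$ gives $\sum_t\delta_v(s,t)(1-Z_t)$ for all $v$ at once. Lemma 1(b) gives all $u_v(s)$, and hence all $\lambda_v(s)$.
* To draw an element of $S_v$, choose $y\in Y_v$ proportionally to its stored sum. Compute $\delta_v(\cdot,y)$ by Lemma 1(c), and choose $s$ proportionally to $\delta_v(s,y)$. Process $s$ as in the previous item, but for this $v$ only.

So a round takes $O(q+ha)$ searches. ∎

## 3 Dealing with Large Neighborhoods

It remains to find guards with a small union. Here we use (2): two non-adjacent neighbors of $v$ always contribute to $C_B(v)$. This fails in weighted graphs, which is why the lower bound of [3] does not apply.

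### 3.1 Sparse graphs

**Lemma 5.** *For every integer $W\ge1$, one can find in $O(m)$ time $W$-guards for all $v\in U$ whose union has size $O(m/W+hW^{3/2})$.*

*Proof.* Call a vertex *light* if its degree is at most $W$, and put $K:=\lceil2W^{3/2}\rceil$. If $v$ has fewer than $K$ light neighbors, set $Y_v:=N(v)$. Otherwise set $Y_v:=\emptyset$. The union contains at most $hK$ light vertices and at most $2m/W$ others.

To justify the second case, fix $K$ light neighbors of $v$. Each of them is non-adjacent to at least $K-W\ge K/2$ of the others. By (2), each such ordered pair contributes at least $1/W$. Hence $C_B(v)\ge K^2/(2W)\ge W^2$, and the empty set is a guard. ∎

### 3.2 Graphs of arbitrary density

We now estimate the entries (2) directly. The time needed for an entry is proportional to its value, so a long computation is itself evidence that $C_B(v)$ is large.

**Lemma 6.** *For every $v$ and every integer $W\ge1$, one can find with high probability a $W$-guard of size at most $4W^2$ in $\tilde O(m+nW^2)$ time.*

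*Proof.* Let $r:=\lceil c\log n\rceil$ for a large constant $c$. Go through the ordered pairs $(x,y)$ of distinct non-adjacent neighbors of $v$. For each, draw uniformly random vertices until $r$ draws have landed in $N(x)\cap N(y)$. Let $\tau_{xy}$ be the number of draws. Abort as soon as the total number of draws exceeds $2rnW^2$. At most $2m+n$ pairs are skipped for being equal or adjacent, so the time bound holds.

For the analysis, define all $\tau_{xy}$ as if we never aborted. By (2), $\mathbb E[\tau_{xy}]=rn\,\delta_v(x,y)$. By Chernoff bounds, with high probability every $\tau_{xy}/(rn)$ is within a factor two of $\delta_v(x,y)$. Assume this event.

If we abort, then $2rnW^2<\sum\tau_{xy}\le2rn\,C_B(v)$, and we may return $\emptyset$. Otherwise, put
$$\mu(y):=\sum_x\frac{\tau_{xy}}{rn},\qquad \mu:=\sum_y\mu(y)\le2C_B(v),$$
and return $Y_v:=\{y:\mu(y)>\mu/(4W^2)\}$. This set has at most $4W^2$ elements. For $x\in N(v)$ and $y\in N(v)\setminus Y_v$ we get $\delta_v(x,y)\le2\mu(y)\le C_B(v)/W^2$. ∎

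### 3.3 Rounding and algorithm summary

**Theorem 1.** *Relative Betweenness Centrality can be solved with high probability in*
$$\tilde O\big(\varepsilon^{-1}\min\{m^{8/5}h^{2/5},\; m\,n^{2/3}h^{1/3}\}\big)$$
*time and $\tilde O(m)$ space on a word RAM with $O(\log n)$-bit words.*

*Proof.* For the first bound, combine Proposition 1 and Lemma 5 with $W=\lceil(m/h)^{2/5}\rceil$. Both $m/W$ and $hW^{3/2}$ are then $O(m^{3/5}h^{2/5})$. For the second, use Lemma 6 with $W=\lceil(n/h)^{1/3}\rceil$. Both $n/W$ and $hW^2$ are then $O(n^{2/3}h^{1/3})$. We store $O(m+h\log n)$ numbers.

Path counts can be exponentially large, so we use floating-point numbers with $O(\log n)$-bit mantissas and exponents. Distances remain exact. Write
$$\widehat C(v)=\sum\delta_v(s,t)Z_t+\sum\delta_v(s,t)X_s-\sum\delta_v(s,t)X_sZ_t.$$
Using Lemma 1 with $g=1$ and $g=Z$, the three sums and all sampling probabilities are computed without subtraction. For any constant $c$, long enough mantissas therefore give relative error $n^{-c}$ in each sum. They also change the distribution of a round by at most $n^{-c}$ in total variation.

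Each sum is nonnegative with mean $C_B(v)$, so all three are at most $100\,C_B(v)$ with probability at least $0.97$. We run the algorithm with $\varepsilon/2$ in place of $\varepsilon$. A round then fails with probability below $1/4$, which suffices for the median. ∎

## 4 Optimality of the Exponents

An instance of **All-Nodes $k$-Cycle** is a digraph with parts $V_0,\dots,V_{k-1}$, in which every arc leads from some $V_j$ to $V_{j+1\bmod k}$. Call $i\in V_0$ *good* if it lies on a $k$-cycle. The question is whether all vertices of $V_0$ are good. Let $N$ be the number of vertices plus arcs.

The hypothesis of [2] is that no $\beta>0$ allows $O(N^{2-\beta})$ time for all $k\ge3$, even on sparse digraphs. We take it to include randomized algorithms.

### 4.1 The construction

Fix $k$, and let $N$ be large. Let $I\subseteq V_0$ be partitioned into at most $h$ *groups* of size at most $\Delta$, and let $W$ be an integer with $h\Delta W\le N^{3/2}$. Label the elements of $I$ by distinct strings of $O(\log N)$ bits. Put
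$$L:=2\lceil2k\log_2N\rceil+1,\qquad M:=2^{(L-1)/2}\ge N^{2k}.$$
We build an undirected graph from the following parts.

**Ports and centers.** Each $i\in I$ has two *ports* $p_i$ and $q_i$, called *partners*. A vertex $z$ is adjacent to all ports. Each group has a *center*, adjacent to the ports of its elements. Let $C$ consist of $z$ and all ports.

**Diluting vertices.** We use a bit gadget in the style of [3]. The family $\mathcal F$ consists of $\{p_i:i\in I\}$, $\{q_i:i\in I\}$, and, for each bit position $j$ and $e\in\{0,1\}$, the set
$$\{p_i:\text{bit $j$ of $i$ is }e\}\cup\{q_i:\text{bit $j$ of $i$ is not }e\}.$$
Two distinct ports share a member of $\mathcal F$ exactly if they are not partners. For each $F\in\mathcal F$, add $W$ vertices adjacent to $z$ and to all of $F$.

**Wings.** The *left wing* has layers $0,\dots,L$, where layer $L$ is $C$. Its edges join consecutive layers.

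* Layer $0$ has a vertex $a_i$ for each $i\in I$. A private path leads from $a_i$ to a copy of $i$ in layer $L-k$.
* For $1\le j<k$, layer $L-k+j$ contains a copy of $V_j$. The arcs of the digraph without $V_0\setminus I$ become edges, where an arc into $i\in I$ is redirected to $q_i$.
* Each $F\in\mathcal F$ has a path through layers $L-k+1,\dots,L-1$. Its first vertex is adjacent to the copy of every $i$ with $p_i\in F$. Its last vertex is adjacent to all of $F$.
* Each layer $j$ with $L-k<j\le L$ has a vertex $z_j$ adjacent to all of layer $j-1$. Here $z_L=z$, and the other $z_j$ are new.

The *right wing* is built in the same way, with $b_i$ in place of $a_i$ and with $p$ and $q$ exchanged. The wings share only $C$.

**Amplifiers and leaves.** Join $a_i$ to $p_i$ by a chain of $(L-1)/2$ four-cycles glued at opposite vertices. This *amplifier* has at most $2L$ vertices and contains $M$ end-to-end paths, all of length $L-1$. Join $b_i$ to $q_i$ likewise. Attach $W$ leaves to every $a_i$ and every $b_i$. Finally, attach leaves to $z$ so that $m\ge N$ and $m=O(n)$.

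The graph has $O(N+h\Delta W\log N)$ edges. In particular, all degrees are at most $N^2$.

**Observation 1.**

1. *A wing vertex in layer $j\ge1$ has distance $L-j$ from $C$, and also from $z$.*
2. *For a vertex of an amplifier, the port of that amplifier is the unique nearest vertex of $C$.*
3. *We have $d(a_i,p_i)=L-1$, and $d(a_i,c)=L$ for $c\in C\setminus\{p_i,q_i\}$. Moreover, $d(a_i,q_i)=L$ if $i$ is good, and $d(a_i,q_i)\ge L+1$ otherwise. The symmetric statements hold for $b_i$.*

*Proof.* A path from layer $j$ first reaches $C$ either inside the wing, after at least $L-j$ steps, or through an amplifier, after at least $j+L-1$ steps. The private paths and the vertices $z_j$ lead to $z$ in $L-j$ steps. This proves parts 1 and 2, and shows that $d(a_i,c)\ge L$ for $c\in C\setminus\{p_i\}$.

The paths for the sets $F\ni p_i$ lead from $a_i$ in $L$ steps to every port except $q_i$. Ports are pairwise non-adjacent, so an $a_i$-$q_i$-path of length $L$ must advance through the wing by one layer per step. Such a path exists exactly if $i$ is good. ∎

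### 4.2 The centrality of a center

**Lemma 7.** *Let $v$ be the center of a group. If all elements of the group are good, then $C_B(v)\le16L^2(\Delta^2/W+\Delta)$. Otherwise, $C_B(v)\ge W^2/5$.*

*Proof.* Call $x\ne v$ *idle* if $d(x,c)\le d(x,v)$ for all $c\in N(v)$. By Lemma 2, the row of an idle vertex in $\delta_v$ is zero. A leaf attached to an idle vertex is idle.

Since $N(v)\subseteq N(z)$, every $x$ with $d(x,z)<d(x,v)$ is idle. This covers $z$, the diluting vertices, and the other centers. By Observation 1, it also covers layers $1,\dots,L-1$ of both wings and the amplifiers of the other groups.

Suppose the whole group is good. By part 3 of Observation 1, its vertices $a_i$ and $b_i$ are idle, and so are their leaves. Hence only vertices in the at most $2\Delta$ amplifiers of the group contribute to $C_B(v)$. Let $x,x'$ lie in the amplifiers of ports $c,c'$. Part 2 and two applications of Lemma 2 give $\delta_v(x,x')\le\delta_v(c,c')$. Unless $c$ and $c'$ are partners, this is at most $1/W$ by (2). Summing gives
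$$C_B(v)\le(2L)^2\big((2\Delta)^2/W+2\Delta\big).$$

Now suppose that some $i$ in the group is not good. Every $a_i$-$b_i$-path meets $C$, so part 3 gives $d(a_i,b_i)\ge2L$. There are $M^2$ paths of length $2L$ through the two amplifiers and $v$.

To bound the number of all shortest paths, split each at its midpoint. A half that starts on a private path has only $k$ free steps, so each side has at most $N^{2k}\le M$ such halves. Any other half crosses the amplifier and takes one more step, so each side has at most $M$ of these per midpoint. If both halves cross amplifiers, the midpoint lies in $N(p_i)\cap N(q_i)=\{v,z\}$.

Counting paths with two, one, and no amplifier halves gives $\sigma_{a_ib_i}\le2M^2+2M^2+M^2$. Thus each of the $W^2$ pairs of a leaf of $a_i$ and a leaf of $b_i$ contributes at least $1/5$. ∎

**Theorem 2.** *Fix $\eta\in[0,1]$ and $\beta\in(0,1/2]$. Suppose that, in graphs with $m=O(n)$, the centralities of at most $m^\eta$ given vertices can be approximated within a factor $m^{o(1)}$ in $O(m^{8/5+2\eta/5-\beta})$ time. Then All-Nodes $k$-Cycle can be solved in $\tilde O(N^{2-\beta/2})$ time for every fixed $k$.*

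*Proof.* Set
$$h:=\lfloor N^\eta\rfloor,\qquad\Delta:=\lceil(N/h)^{3/5}\rceil,\qquad W:=\lceil N^{\beta/4}(N/h)^{2/5}\rceil.$$
Split $V_0$ into $O((N/h)^{2/5})$ sets $I$ of size at most $h\Delta$. For each, build the graph above, which has $\tilde O(N^{1+\beta/4})$ edges, and approximate the centralities of its centers. A randomized algorithm is repeated $O(\log N)$ times.

The two bounds of Lemma 7 are $\tilde O((N/h)^{4/5})$ and $\Omega(N^{\beta/2}(N/h)^{4/5})$. The approximation therefore tells us which groups are entirely good. The total time is
$$\tilde O\big(N^{2(1-\eta)/5}\cdot N^{(1+\beta/4)(8/5+2\eta/5-\beta)}\big)\subseteq\tilde O(N^{2-\beta/2}).\qquad∎$$

Under the hypothesis, the case $\eta=0$ shows that $8/5$ is the optimal exponent for one vertex. The case $\eta=1$ shows that Brandes' algorithm is essentially optimal on sparse graphs even for approximating all vertices.

## 5 High Precision on Planar Graphs

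In **Orthogonal Vectors**, we are given $N$ vectors $u_s$ and $N$ vectors $w_t$ in $\{0,1\}^d$, and we ask whether $\langle u_s,w_t\rangle=0$ for some pair. The moderate-dimension conjecture [18] says that no $\beta>0$ allows $N^{2-\beta}d^{O(1)}$ time.

The usual reductions join each vector to its coordinates, which is far from planar. We instead hide the vectors in the low-order bits of path counts in a grid-like network. The division in the definition of $C_B$ then produces all powers of the inner products.

Notation in this section is independent of the previous ones. We may assume $2\le d\le N$. Put $T:=N+d$, and index the vectors by $s,t\in\{d+1,\dots,T\}$. Let $R$ be the least power of two with $R\ge T^{10d}$.

### 5.1 Encoding vectors in a planar network

Let $\Gamma$ be the digraph on the pairs $(s,i)$ with $s\ge0$, $0\le i\le d$, and $s+i\le T$. For $s\ge1$, it has a *straight* arc $(s,i)\to(s-1,i)$ of weight one. If also $i<d$, it has a *diagonal* arc $(s,i)\to(s-1,i+1)$ of weight $\omega_{s,i}$. Drawing $(s,i)$ at the point $(-s,-i)$ shows that $\Gamma$ is planar. The weight of a path is the product of its arc weights.

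With all weights equal to one, there are $\binom sj$ paths from $(s,0)$ to $(0,j)$. Every small perturbation of these numbers can also be realized. This is a quantitative instance of the classical correspondence between totally positive matrices and planar networks; see [16].

**Lemma 8.** *Let $A=(A_{s,j})$, for $0\le s\le T$ and $0\le j\le d$, be a rational matrix with $|A_{s,j}-\binom sj|\le R^{-5}$. Assume $A_{s,j}=\binom sj$ whenever $j=0$ or $s\le d$. Then there are weights $\omega_{s,i}\in[1/2,3/2]$ such that the paths from $(s,0)$ to $(0,j)$ have total weight $A_{s,j}$. Each weight is computable in polynomial time from $O(d)$ rows of $A$.*

The proof is in Appendix A.

Put $c_s:=\big(\binom s1,\dots,\binom sd\big)$, and fix $\alpha,\alpha'\in\{0,\dots,d\}$. Take a left copy of $\Gamma$ realizing the rows $(1,\,c_s+\alpha R^{-6}u_s)$ for $s>d$. Take a right copy realizing the rows $(1,\,c_t+\alpha'R^{-6}w_t)$ for $t>d$, mirror it, and reverse its arcs.

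For each $j$, add a *bridge* from the left $(0,j)$ to the right $(0,j)$. Its weight is $1$ for $j=0$ and $R^{-4}$ otherwise. The resulting network is planar. Let $v$ be the left vertex $(0,0)$.

Among the paths from the left $(s,0)$ to the right $(t,0)$, those through $v$ have total weight one. With $H:=R^{-8}$, the weighted fraction of paths through $v$, summed over all $s,t>d$, is therefore $\Phi(\alpha H,\alpha'H)$, where
$$\Phi(X,Y):=\sum_{s,t>d}\frac1{1+\langle R^{-2}c_s+Xu_s,\;R^{-2}c_t+Yw_t\rangle}.$$

**Lemma 9.** *Given all values $\Phi(\alpha H,\alpha'H)$ within additive error $R^{-17d}$, one can compute in $(d\log N)^{O(1)}$ time, for every $j$, the number of pairs with $\langle u_s,w_t\rangle=j$.*

The proof, in Appendix B, extracts the sums $\sum_{s,t}\langle u_s,w_t\rangle^r$ by finite differences.

### 5.2 Removing weights and directions

**Lemma 10.** *Each $\Phi(\alpha H,\alpha'H)$ can be obtained within $R^{-17d}$ from the centrality of one vertex in each of four graphs, given within $R^{-18d}$. These graphs are unweighted, undirected, connected, planar, and bipartite. They have maximum degree three and $O(Nd^4\log N)$ vertices, and can be built in $N(d\log N)^{O(1)}$ time.*

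*Proof.* We first make the weights integral. Let $Q:=R^{20d}$, and replace each diagonal weight $\omega$ by $\lceil Q\omega\rceil$. Give bridge $0$ the weight $R^4Q^{2d}$, and bridge $j\ge1$ the weight $Q^{2(d-j)}$.

A path from the left $(s,0)$ to the right $(t,0)$ over bridge $j$ has exactly $2j$ diagonal arcs. Its weight is thus multiplied by $R^4Q^{2d}$ and by a rounding factor in $[1,(1+2/Q)^{2d}]\subseteq[1,1+8d/Q]$. The sum of the fractions changes by at most $8dN^2/Q\le R^{-19d}$. All weights are now positive integers with $\ell=O(d^3\log N)$ bits.

For each arc, take two paths $x_0\dots x_{4\ell}$ and $y_0\dots y_{4\ell}$, where the index is the layer. For $i=0,\dots,\ell-1$, add a vertex in layer $4i+1$ adjacent to $y_{4i}$ and $y_{4i+2}$. Also add the edge $x_{4i+2}y_{4i+3}$ if the $(i+1)$-st most significant bit of the arc's weight is one.

Each stage doubles the number of layer-increasing paths from $x_0$ to the current $y$-vertex and then adds the bit. So the number of such paths from $x_0$ to $y_{4\ell}$ equals the weight. This gadget is connected and planar with maximum degree three. Its terminals $x_0$ and $y_{4\ell}$ have degree one and lie on the outer face.

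Replace every network vertex by an edge between an *entry* and an *exit*. Replace every arc by its gadget, running from the exit of its tail to the entry of its head. Let $v$ now denote the entry of the left $(0,0)$. Network vertices have at most two incoming and two outgoing arcs, so the result is planar with maximum degree three.

All edges join consecutive layers, so the graph is bipartite. The entry of a left $(s,0)$ and the exit of a right $(t,0)$ are joined by a layer-increasing path. The shortest paths between them are therefore exactly the layer-increasing ones.

It remains to isolate these pairs. For $s,t>d$, these entries and exits have degree at most two, so each can receive a leaf. Form $G_{00},G_{10},G_{01},G_{11}$ by adding no leaves, the left leaves, the right leaves, or both. Leaves do not affect shortest paths between other vertices. Hence
$$\tfrac12\big(C_B^{G_{11}}(v)-C_B^{G_{10}}(v)-C_B^{G_{01}}(v)+C_B^{G_{00}}(v)\big)$$
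is exactly the sum of the fractions. The total error is at most $2R^{-18d}+R^{-19d}\le R^{-17d}$. ∎

**Theorem 3.** *Fix $\beta\in(0,1)$. Suppose that the centrality of one given vertex in an unweighted planar bipartite graph of maximum degree three can be computed within additive error $2^{-b}$ in $n^{2-\beta}b^{O(1)}$ time. Then Orthogonal Vectors can be solved in $N^{2-\beta}(d\log N)^{O(1)}$ time. Within this time one can even count the pairs with each possible inner product.*

*Proof.* Run the assumed algorithm on the $4(d+1)^2$ graphs of Lemma 10, with $b=18d\log_2R=O(d^2\log N)$. If it is randomized, take medians of $O(\log N)$ runs. Then apply Lemma 9. ∎

Brandes' algorithm with $(b+O(\log n))$-bit floating-point numbers attains this accuracy in $n^2(b+\log n)^{O(1)}$ time on planar graphs. So the exponent two is tight under the conjecture.

The counting statement gives further evidence of hardness. In Williams' reduction from satisfiability [25], inner products count unsatisfied clauses. The assumed algorithm would thus solve Max-SAT with $\nu$ variables and $2^{o(\nu)}$ clauses of unbounded width in $2^{(1-\beta/2+o(1))\nu}$ time.

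## 6 Conclusion

With constant relative error, Brandes' bound can be beaten polynomially on every unweighted undirected graph, for any $n^{1-\Omega(1)}$ prescribed vertices. Our reductions give conditional evidence that neither the error nor the restriction on the number of vertices can be removed.

Theorem 3 also bears on the question of Bentert et al. [6] about parameters beyond the feedback edge number. Under the conjecture, genus, distance to planarity, distance to bipartiteness, and maximum degree do not yield a truly subquadratic exact algorithm, even when combined.

We have not shown that the bound $mn^{2/3}h^{1/3}$ or the linear dependence on $1/\varepsilon$ is optimal. Moreover, our planar reduction needs more than $O(\log n)$ bits of precision, so it does not cover inverse-polynomial error.

## A Proof of Lemma 8

We use the maximum norm on vectors and the induced norm on matrices. Fix a vertex $(s,i)$ of $\Gamma$. Let $M$ be the submatrix of $A$ with rows $s,\dots,s+i$ and columns $0,\dots,i$. Let $M_0$ be the corresponding matrix of binomial coefficients. Vandermonde's identity gives
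$$M_0=\Big(\tbinom rl\Big)_{r,l}\cdot\Big(\tbinom s{j-l}\Big)_{l,j}.$$
The inverses of the two factors have entries $(-1)^{r-l}\binom rl$ and $\binom{-s}{j-l}$. Thus $\|M_0^{-1}\|\le2^d(d+1)T^d\le R$. Since $\|M-M_0\|\le R^{-4}$, the matrix $M$ is invertible and $\|M^{-1}\|\le2R$.

A vector in the span of rows $s,\dots,s+i$ of $A$ is therefore determined by its coordinates $0,\dots,i$. Let $F_{s,i}$ be the vector in this span for which these coordinates are $(0,\dots,0,1)$. In the unperturbed matrix it is the $i$-th forward difference of the rows, namely $\big(\binom s{j-i}\big)_j$, whose coordinate $i+1$ equals $s$.

For $i<d$, coordinate $i+1$ of $F_{s,i}$ is the last entry of $\xi:=M^{-1}g$, where $g$ is column $i+1$ of $A$ restricted to the same rows. Let $g_0$ and $\xi_0$ be the unperturbed versions. Then $\|\xi_0\|\le R^2$, and
$$\|\xi-\xi_0\|=\big\|M^{-1}\big(g-g_0-(M-M_0)\xi_0\big)\big\|\le2R\,(R^{-5}+R^{-2})\le\tfrac14.$$
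Hence $|F_{s,i}(i+1)-s|\le1/4$. For $s\ge1$ and $i<d$, define
$$\omega_{s,i}:=F_{s,i}(i+1)-F_{s-1,i}(i+1)\in[1/2,3/2].$$
Computing this weight requires solving two linear systems of order at most $d$.

The difference $F_{s,i}-F_{s-1,i}$ lies in the span of rows $s-1,\dots,s+i$. Its coordinates $0,\dots,i+1$ are $(0,\dots,0,\omega_{s,i})$. By uniqueness,
$$F_{s,i}=F_{s-1,i}+\omega_{s,i}F_{s-1,i+1}.$$
Moreover, $F_{s,d}$ is the unit vector $e_d$ for every $s$. Also $F_{0,i}=e_i$, because rows $0,\dots,d$ are unperturbed.

These are the recurrence and boundary conditions for path weights in $\Gamma$. So $F_{s,i}(j)$ is the total weight of the paths from $(s,i)$ to $(0,j)$. Finally, $F_{s,0}$ is row $s$ of $A$, since $A_{s,0}=1$. ∎

## B Proof of Lemma 9

For $0\le r\le d$, put $S_r:=\sum_{s,t}\langle u_s,w_t\rangle^r$, with $0^0=1$. The coefficient of $X^rY^r$ in
$$\Phi_0(X,Y):=\sum_{s,t}\frac1{1+XY\langle u_s,w_t\rangle}$$
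is $(-1)^rS_r$.

Let $\rho:=1/(2d)$, and consider complex $X,Y$ with $|X|,|Y|\le\rho$. Then $|XY\langle u_s,w_t\rangle|\le1/8$. The entries of $R^{-2}c_s$ are at most $1/R$, so corresponding denominators of $\Phi$ and $\Phi_0$ differ by at most $3d/R$. All denominators thus have absolute value at least $1/2$. Both functions are holomorphic on this closed polydisc, and
$$|\Phi|\le2N^2,\qquad|\Phi-\Phi_0|\le12dN^2/R.$$

Let $P(X):=\prod_{\alpha=0}^r(X-\alpha H)$. By the residue theorem on the circles $|X|=|Y|=\rho$,
$$D_r:=\frac1{(r!\,H^r)^2}\sum_{\alpha,\alpha'=0}^r(-1)^{\alpha+\alpha'}\binom r\alpha\binom r{\alpha'}\Phi(\alpha H,\alpha'H)=\frac1{(2\pi\mathrm i)^2}\oint\!\!\oint\frac{\Phi(X,Y)}{P(X)P(Y)}\,dX\,dY.$$
By Cauchy's formula, the same integral with integrand $\Phi_0/(XY)^{r+1}$ equals $(-1)^rS_r$.

On these circles, $\kappa:=(XY)^{r+1}/(P(X)P(Y))$ is a product of at most $2d$ factors $(1-\zeta)^{-1}$ with $|\zeta|\le2d^2H$. Hence $|\kappa-1|\le8d^3H\le1/R$. Comparing the two integrals and using $T\ge2d\ge4$ gives
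$$|D_r-(-1)^rS_r|\le\rho^{-2r}\max|\kappa\Phi-\Phi_0|\le\frac{(2d)^{2d}N^2(2+12d)}R\le\frac{T^{2d+5}}{T^{10d}}<\frac14.$$

Errors of $R^{-17d}$ in the values of $\Phi$ change $D_r$ by at most
$$\frac{4^r}{(r!)^2}\,R^{16r-17d}\le4R^{-d}<\frac14.$$
Rounding to the nearest integer therefore recovers every $S_r$.

Let $N_j$ be the number of pairs with inner product $j$. The equations $\sum_{j=0}^dN_jj^r=S_r$ for $0\le r\le d$ form an invertible Vandermonde system, which we solve exactly. All numbers involved have $(d\log N)^{O(1)}$ bits. ∎
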